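\documentclass{scrartcl}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\EXP}{\mathbf{E}}
\newcommand{\PROB}{\mathbf{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\av}{\mathop{\mathrm{av}}}
\newcommand{\Proof}{\noindent\textbf{Proof.} }
\newcommand{\Remark}[1]{\medskip\noindent\textbf{Remark #1.} }
\allowdisplaybreaks
\begin{document}

\begin{center}
{\LARGE\bfseries On the exponential advantage of representation learning by gradient descent in distribution-free regression}

\vspace{0.5cm}
Claude. Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract}\\
Regression estimation by an over-parametrized neural network with one hidden layer is studied. The weights are initialized randomly, and all of them are trained by gradient descent with a constant stepsize, without added noise or regularization. A class of functions on a subset of $\{-1,1\}^d$ is constructed such that, for every distribution of the data, the estimate is up to $\epsilon$ as good as the best function in the class, with sample size and running time polynomial in $d$ and $1/\epsilon$. To learn the same class, every linear model with fixed or random features needs dimension $2^{\Omega(d)}$, every kernel estimate needs norm $2^{\Omega(d)}$, and every statistical query algorithm needs exponentially many queries or an exponentially small tolerance. So the exponential advantage of learned over guessed representations does not depend on distributional assumptions.

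\section{Introduction}

The success of neural networks is usually attributed to their ability to adapt the hidden layers to the data. Results which hold for arbitrary distributions tend to rest on another mechanism. Drews and Kohler (2022) proved that an over-parametrized deep network trained by gradient descent is universally consistent, and rates of convergence followed (cf., e.g., Kohler and Krzy\.zak (2022) and Kohler (2025)). In their proof the inner weights stay near their random initial values and only the outer weights have to be fitted. They call this \textit{representation guessing}, as opposed to \textit{representation learning}.

Representation learning is known to beat guessing for particular distributions of the input (cf., e.g., Allen-Zhu and Li (2019), Daniely and Malach (2020) and Damian, Lee and Soltanolkotabi (2022)). On the other hand, Karchmer and Malach (2025) showed that distribution-free learning with mini-batch gradients of limited precision implies approximation by random features in an average sense. Feldman, Kamath and Srebro (2026) asked whether everything which (stochastic) gradient descent on an ordinary network learns under all input distributions can also be learned by a linear model.

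The first negative answers are recent. They are stated in terms of the \textit{dimension complexity} of a class, which is the least number of fixed features whose linear combinations reproduce all signs of all its members. Patel (2026) proved a superpolynomial separation for statistical query algorithms. Barzilai (2026) obtained a separation for networks trained by stochastic gradient descent with injected noise. Chen, Liang and Wang (2026) settled the case of ordinary stochastic gradient descent on ReLU networks: their learner reaches a constant error with a quasipolynomial budget, and the dimension complexity is superpolynomial in this budget.

However, a large dimension complexity does not prevent a linear model from \textit{learning} a class. The features may be random and small errors are allowed, and Kamath, Montasser and Srebro (2020) showed that this can reduce the dimension exponentially. Representation guessing uses both freedoms.

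In this paper we treat the question in the framework of regression estimation. Let $(X,Y)$, $(X_1,Y_1)$, \dots, $(X_n,Y_n)$ be i.i.d.\ with values in $\{-1,1\}^d\times[-1,1]$, and let $m(x)=\EXP\{Y|X=x\}$. An estimate $m_n$ computed from $\mathcal D_n=\{(X_1,Y_1),\dots,(X_n,Y_n)\}$ is judged by its $L_2$ error $\int|m_n(x)-m(x)|^2\PROB_X(dx)$.

We construct a class which plain gradient descent learns under every distribution on its domain, with arbitrary noise in the responses, to every accuracy and in polynomial time. With random features, dimension $2^{\Omega(d)}$ is needed to do noticeably better than the estimate zero. Up to the constant in the exponent no larger gap is possible. The same class is exponentially hard for all statistical query algorithms in the sense of Kearns (1998), although these are commonly used as a model of gradient descent. Abbe and Sandon (2020) and Abbe et al.\ (2021) showed that gradient methods can surpass statistical queries if architecture and initial weights are programmed to emulate an algorithm. As far as we know, ours is the first exponential separation of this kind for a fully connected network with i.i.d.\ initial weights.

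The proof rests on one observation. If the initial inner weights are large, most neurons are saturated at all data points, but a sufficient fraction is unsaturated at exactly three of them. The first gradient step overwrites the weights of such a neuron with a combination of these three points, and afterwards the neuron is saturated everywhere and stays fixed. The network can then compare a new input with stored examples. Our class consists of the lines of a finite geometry, encoded so that these comparisons reveal whether a point lies on the unknown line.

Several ingredients come from earlier work. Balcan and Blum (2006) used examples as landmarks, and neurons whose gradients expose single examples appear in attacks on federated learning (cf., e.g., Boenisch et al.\ (2023)). A large first step followed by an online convex analysis of the outer weights was used by Daniely and Malach (2020). Finite geometries are known to be hard for linear models (cf.\ Alon, Moran and Yehudayoff (2016), building on Forster (2002)) and for statistical queries (cf.\ Feldman (2017)), and our lower bounds adapt these arguments. Our encoding contains a two-source extractor in the sense of Chor and Goldreich (1988). The new part is the proof that gradient descent learns such a class.

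We use the following notation. We set $D=d+1$, and for $x,z\in\{-1,1\}^d$ we write $\bar x=(1,x)\in\R^D$, with components numbered $0,\dots,d$, and $\kappa(x,z)=\bar x^T\bar z$. The Euclidean norm is $\|\cdot\|$, the arithmetic mean over a finite set is $\av$, and $T_1z=\max\{-1,\min\{1,z\}\}$. The constants $c_1,c_2,\dots$ are positive and absolute; in particular they do not depend on $d$.

The estimate is defined in Section \ref{se2}, the results are stated in Section \ref{se3}, and Section \ref{se4} contains the proofs.

\section{Definition of the estimate}\label{se2}

Let $\sigma(z)=1/(1+e^{-z})$, let $K_n\ge n$ be an arbitrary integer, and set
\[
f_{\ba,\bw}(x)=\gamma_n\sum_{k=1}^{K_n}a_k\,\sigma(w_k^T\bar x)\qquad(a_k\in\R,\ w_k\in\R^D).
\]
All initial weights are independent of each other and of the data. The $a_k^{(0)}$ are uniform on $\{-1,1\}$, and the components of the $w_k^{(0)}$ are $N(0,s_n^2)$ distributed. With $\rho(y,z)=(y-z)^2$ let
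\[
F_n(f)=\frac1n\sum_{i=1}^n\rho(Y_i,f(X_i)).
\]
We perform $n$ steps of gradient descent,
\[
(\ba^{(t+1)},\bw^{(t+1)})=(\ba^{(t)},\bw^{(t)})-\lambda_n\nabla_{(\ba,\bw)}F_n(f_{\ba^{(t)},\bw^{(t)}}),
\]
where
\begin{equation}\label{par}
\gamma_n=\frac{1}{n^6K_n},\qquad s_n=n^{16/15},\qquad\lambda_n=\frac{n^{-2/15}}{\gamma_n^2K_n}.
\end{equation}
Write $f_t=f_{\ba^{(t)},\bw^{(t)}}$, and let $\hat t\in\{0,\dots,n\}$ minimize $F_n(f_t)$. The estimate is
\[
m_n(x)=T_1f_{\hat t}(x).
\]
The small factor $\gamma_n$ makes the same stepsize small for the outer and large for the inner weights. Nothing in this definition depends on the class introduced next.

\section{Main results}\label{se3}

Let $q=2^r$. On $\Fq^4$ consider the symplectic form
\[
\langle\xi,\zeta\rangle=\xi_1\zeta_2+\xi_2\zeta_1+\xi_3\zeta_4+\xi_4\zeta_3.
\]
A \textit{point} is a one-dimensional subspace, represented by its vector whose first nonzero component is one. A \textit{line} is the set of points in a two-dimensional subspace on which the form vanishes. There are $N=(q+1)(q^2+1)\le2q^3$ points. Each line has $q+1$ points and each point lies on $q+1$ lines, so the set $\Li$ of lines has $N$ elements. A line is its own orthogonal complement, hence a point outside a line is orthogonal to exactly one point of it.

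Set $d=512r$, so that $q=2^{d/512}$. Lemma \ref{le1} below identifies the points with the elements of a set $\X\subseteq\{-1,1\}^d$. Our class consists of the functions
\[
h_\ell(x)=2\cdot1_\ell(x)-1\qquad(\ell\in\Li).
\]

\begin{theorem}\label{th1}
Let $r$ be sufficiently large and let $m_n$ be defined as in Section \ref{se2}. For every $n$ and every distribution of $(X,Y)$ on $\X\times[-1,1]$,
\[
\EXP\int|m_n-m|^2d\PROB_X\le\min_{\ell\in\Li,\ 0\le\theta\le1}\int|\theta h_\ell-m|^2d\PROB_X+c_1\,d^{26}\,n^{-1/15}.
\]
\end{theorem}

For the lower bounds let $\mu_\ell$ be the mean of the uniform distributions on $\ell$ and on $\X$. For an estimate $\tilde m$ set
\[
\mathrm{err}(\tilde m)=\max_{\ell\in\Li}\EXP\int|\tilde m-h_\ell|^2d\mu_\ell,
\]
where the data have the distribution given by $X\sim\mu_\ell$ and $Y=h_\ell(X)$. The estimate zero has error one. A \textit{statistical query} with tolerance $\tau$ is a function $\varphi$ with values in $[-1,1]$. It is answered by an adversarially chosen number within distance $\tau$ of $\EXP\varphi(X,Y)$.

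\begin{theorem}\label{th2}
\textbf{a)} The dimension complexity of $\{h_\ell:\ell\in\Li\}$ is at least $\sqrt{q/2}$.

\noindent\textbf{b)} If $\tilde m$ lies in a linear space of dimension $M$, then $\mathrm{err}(\tilde m)\ge1-4M/q$.

\noindent\textbf{c)} If $\tilde m$ has norm at most $M$ in a reproducing kernel Hilbert space whose kernel is bounded by one, then $\mathrm{err}(\tilde m)\ge1-M\sqrt{8/q}$.

\noindent\textbf{d)} If $\tilde m$ is computed by a randomized algorithm whose only access to the data consists of $M$ adaptive statistical queries with tolerance $\tau$, then for suitable answers $\mathrm{err}(\tilde m)\ge1-4/q-2M/(q\tau^2)$.

\noindent In b) and c) the space may be random, with any distribution not depending on $\ell$.
\end{theorem}

The domain can be enlarged to the whole cube if the empirical risk is formed with the squared hinge loss.

\begin{theorem}\label{th3}
For every sufficiently large $r$ there are $d\le r^{c_2}$ and an identification of the points with a set $\X\subseteq\{-1,1\}^d$ with the following property. Define $h_\ell=2\cdot1_\ell-1$ on all of $\{-1,1\}^d$, and define $m_n$ as in Section \ref{se2} with $\rho(y,z)=\max\{1-yz,0\}^2$. Then for every $n$, every $\ell\in\Li$, every distribution of $X$ on $\{-1,1\}^d$ and $Y=h_\ell(X)$,
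\[
\EXP\int|m_n-h_\ell|^2d\PROB_X\le c_3\,d^{26}\,n^{-1/30}.
\]
Theorem \ref{th2} holds for this class as well, with $q\ge2^{d^{1/c_2}}$.
\end{theorem}

\Remark{1} For $K_n=n$ the estimate requires $O(n^3d)$ arithmetic operations and evaluations of $\sigma$. So it reaches excess error $\epsilon$ in time polynomial in $d$ and $1/\epsilon$. We have not optimized exponents or constants. For $Y=h_\ell(X)$ the $L_2$ error also bounds the probability that the sign of $m_n(X)$ is wrong.

\Remark{2} Theorem \ref{th2} b) applies to every network whose inner weights are kept at their initial values, and to every network linearized at its initialization, whatever its depth, activation function and initial distribution. The competing estimates may also use any other encoding of the points. Since dimension $2^d$ always suffices, the gap between Theorems \ref{th1} and \ref{th2} is optimal up to the constant in the exponent.

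\Remark{3} By Theorem \ref{th2} d), even $q^{1/3}/10$ expectations known up to the exponentially small error $q^{-1/3}$ do not suffice. Gradient descent succeeds here because the empirical gradient contains individual examples, and not because it approximates the gradient of the true risk.

\Remark{4} We use the logistic squasher and full gradients, so we make no claim about the specific ReLU model treated by Chen, Liang and Wang (2026). Parts b) and c) concern the linear estimate itself, not its sign or truncation. Analogous dimension bounds for the misclassification error are tied to open problems on threshold circuits (cf.\ Kamath, Montasser and Srebro (2020)).

\section{Proofs}\label{se4}

\subsection{Auxiliary results}

We say that three points of $\{-1,1\}^d$ are \textit{in general position} if each of them has a component in which it differs from both others.

\begin{lemma}\label{le1}
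For $r$ sufficiently large and $d=512r$ there is a bijection from the points onto a set $\X\subseteq\{-1,1\}^d$ with the following properties.
\begin{itemize}
\item[(C1)] For $x,z\in\X$ the integer $\kappa(x,z)$ is positive and congruent to $1$ or $5$ modulo $8$. We set $\chi(x,z)=1$ in the first and $\chi(x,z)=-1$ in the second case. If $x$ and $z$ lie on a common line, then $\chi(x,z)=1$.
\item[(C2)] Any three distinct elements of $\X$ are in general position.
\item[(C3)] Let $\chi_P(x)=\av_{z\in P}\chi(x,z)$. If $\ell\in\Li$, $P\subseteq\ell$ and $p=|P|\ge d^3$, then $|\chi_P(x)|>p^{-1/16}$ holds for at most $p$ points $x\in\X\setminus\ell$.
\end{itemize}
If (C3) is required only for $p=d^3$, the bijection can be chosen to be computable by a Boolean circuit of size polynomial in $r$.
\end{lemma}

\Proof In the \textit{first step} we define a random encoding and show (C1). Assign independent uniform vectors $g(\xi)\in\Fq^{32}$ to the points. Expand $(\xi_1g(\xi),\xi_3g(\xi))$ in a basis of $\Fq$ over $\mathbb F_2$, and expand $(\xi_2g(\xi),\xi_4g(\xi))$ in the dual basis with respect to the trace. This gives $A(\xi),B(\xi)\in\mathbb F_2^{64r}$ with
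\[
A(\xi)^TB(\zeta)+A(\zeta)^TB(\xi)=\mathrm{Tr}\big(\langle\xi,\zeta\rangle\,g(\xi)^Tg(\zeta)\big)=:b(\xi,\zeta)\in\{0,1\}.
\]
Replace each pair of bits $(A_i(\xi),B_i(\xi))$ by a block according to
\[
00\mapsto00000000,\quad10\mapsto11110000,\quad01\mapsto11101000,\quad11\mapsto11100100,
\]
and then replace $0$ by $1$ and $1$ by $-1$. Two blocks have Hamming distance $2$ if $A_i(\xi)B_i(\zeta)+A_i(\zeta)B_i(\xi)=1$, and distance $0$ or $4$ otherwise. So the distance $\Delta$ of two code words satisfies $\Delta\le d/2$ and $\Delta\equiv2b(\xi,\zeta)$ modulo $4$. Since $\kappa=d+1-2\Delta$, we get (C1) with $\chi=(-1)^b$.

In the \textit{second step} we show (C2). Let $\xi,\zeta,\zeta'$ be distinct and choose $i$ with $\xi_i\ne0$. The $32r$ bits of $\xi_ig(\xi)$ are uniform and independent of $g(\zeta),g(\zeta')$, and $\zeta_ig(\zeta)+\zeta_i'g(\zeta')$ is uniform or zero. Hence, except with probability $(3/4)^{32r}\le q^{-13}$, there is a position where the bits of $\zeta$ and $\zeta'$ agree and that of $\xi$ differs. There the block of $\xi$ differs from both other blocks, and by inspection one of its components differs from both. There are at most $8q^9$ triples. So (C2) and injectivity fail with probability at most $8q^{-4}$.

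In the \textit{third step} we prepare (C3). Fix $\ell$ and $p$ with $d^3\le p\le q+1$, and set $\epsilon=p^{-1/16}$. For $y,v\in\Fq^{32}$ let $\psi(y,v)=(-1)^{\mathrm{Tr}(y^Tv)}$. For $\xi\notin\ell$ and $\zeta\in\ell$ let $v_\xi(\zeta)=\langle\xi,\zeta\rangle g(\zeta)$, and for $P\subseteq\ell$ with $|P|=p$ let
\[
Z^\pm(\xi,P)=\Big\{y\in\Fq^{32}:\pm\av_{\zeta\in P}\psi(y,v_\xi(\zeta))>\epsilon\Big\}.
\]
We show that, except with probability $q^{-d}$, all these sets have at most $q^{26}$ elements.

Assume that one of them, say $Z$, is larger, and set $\hat Z(v)=\av_{y\in Z}\psi(y,v)$. Parseval's identity gives $\sum_v\hat Z(v)^2=q^{32}/|Z|<q^6$. Since $|\av_{\zeta\in P}\hat Z(v_\xi(\zeta))|>\epsilon$, at least $\epsilon p/2$ points $\zeta\in P$ satisfy $|\hat Z(v_\xi(\zeta))|>\epsilon/2$. Let $j=\lceil128d/\epsilon^2\rceil$. By Hoeffding's inequality and a union bound over the $2^{d/16}$ values of $v$, there are $y_1,\dots,y_j\in Z$ with $|\av_i\psi(y_i,v)-\hat Z(v)|\le\epsilon/8$ for all $v$. The set
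\[
C=\{v:|\av_i\psi(y_i,v)|>3\epsilon/8\}
\]
contains $v_\xi(\zeta)$ for at least $\epsilon p/2$ points $\zeta\in\ell$. It is contained in $\{|\hat Z|>\epsilon/4\}$, so $|C|\le16q^6/\epsilon^2\le q^7$.

There are at most $q^{32j}$ sets of this form and size, and their list does not depend on $g$. For fixed $\xi$, one of the vectors $v_\xi(\zeta)$ is zero and the other $q$ are independent and uniform. Put $k=\lceil\epsilon p/2\rceil-1$. A fixed set $C$ contains $k$ of the latter with probability at most $(q\cdot q^{-25})^k$. So the probability in question is at most $2q^{3+32j-24k}$. For large $d$ this is at most $q^{-d}$, because $\epsilon p\ge d^{39/16}/\epsilon^2$.

In the \textit{fourth step} we finish the proof. We have $|\chi_P(\xi)|>\epsilon$ if and only if $g(\xi)\in Z^+(\xi,P)\cup Z^-(\xi,P)$. These sets depend only on the values of $g$ on $P$. Fix $P$ and $p$ points $\xi\notin\ell$. The probability that for each of them the union has at most $2q^{26}$ elements and contains $g(\xi)$ is at most $(2q^{-6})^p$. There are at most $(2q)^p(2q^3)^p$ choices, and $(8q^{-2})^p\le q^{-d}$. Summing over $\ell$ and $p$, we see that (C3) fails with probability at most $8q^{4-d}$. Hence a suitable $g$ exists.

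For a single $p$ we have used only that any $2p$ values of $g$ are independent. So for $p=d^3$ we may identify $\Fq^{32}$ with $\mathbb F_{q^{32}}$, regard $\Fq^4$ as a subspace, and let $g$ be a uniformly chosen polynomial of degree less than $2d^3$. This gives the last assertion. \hfill$\Box$

\medskip
The $L_2$ error of $m_n$ is at most $4$. After enlarging $c_1$ and $c_3$ we may therefore assume from now on that
\begin{equation}\label{large}
n\ge n_0\quad\text{and}\quad D\le n^{1/100}
\end{equation}
for a sufficiently large absolute constant $n_0$. We abbreviate
\[
K=K_n,\qquad L=n^{1/30},\qquad\tau_n=L/s_n=1/(nL),\qquad p=\lceil n^{4/5}\rceil.
\]
The following lemmas hold for both loss functions, with $Y\in\{-1,1\}$ in the case of the squared hinge loss. In both cases $\rho$ is convex in $z$, $\sqrt\rho$ is $1$-Lipschitz in $z$, $(\partial\rho/\partial z)^2=4\rho$ and $\rho(y,0)\le1$.

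In Lemmas \ref{le2}--\ref{le7} the data are fixed, and probabilities refer to the initialization. We set
\[
S=\{X_1,\dots,X_n\},\qquad Y(x)=\sum_{i:X_i=x}Y_i\quad(x\in S),
\]
and we write $\beta^{(t)}=\gamma_n\ba^{(t)}$ and $f_{t,\beta}(x)=\sum_k\beta_k\,\sigma(\bar x^Tw_k^{(t)})$.

\begin{lemma}\label{le2}
We have $\sum_k|\beta_k^{(t)}|\le2n^{13/30}$ for $0\le t\le n$, and for every $\beta\in\R^K$
\[
F_n(f_{\hat t})\le\max_{1\le t\le n}F_n(f_{t,\beta})+(1+K\|\beta\|^2)\,n^{-13/15}+8n^{-2/15}.
\]
\end{lemma}

\Proof Let $\eta=\lambda_n\gamma_n^2=n^{-2/15}/K$. The vector $\beta^{(t+1)}$ results from $\beta^{(t)}$ by a gradient step of size $\eta$ for the convex function $\beta\mapsto F_n(f_{t,\beta})$. The squared norm of this gradient is at most $4KF_n(f_t)$. Hence
\[
\|\beta^{(t+1)}-\beta\|^2\le\|\beta^{(t)}-\beta\|^2-2\eta(1-2n^{-2/15})F_n(f_t)+2\eta F_n(f_{t,\beta}).
\]
The choice $\beta=0$ gives $K\|\beta^{(t)}\|^2\le n^{-12}+2tn^{-2/15}$. This implies the first assertion and $K\|\beta^{(1)}\|^2\le1$. For general $\beta$ we sum over $t=1,\dots,n$, with $\beta^{(n+1)}$ defined by one more step, and divide by $2\eta n$. This yields
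\[
(1-2n^{-2/15})F_n(f_{\hat t})\le\max_{1\le t\le n}F_n(f_{t,\beta})+(1+K\|\beta\|^2)\,n^{-13/15}.
\]
Finally, $F_n(f_{\hat t})\le F_n(f_0)\le4$. \hfill$\Box$

\begin{lemma}\label{le3}
Let $t_0\in\{0,1\}$ and assume $|\bar x^Tw_k^{(t_0)}|\ge L$ for all $x\in S$. Then
\[
\big|\sigma(\bar x^Tw_k^{(t)})-1_{\{\bar x^Tw_k^{(t_0)}>0\}}\big|\le1/n\qquad(x\in S,\ t_0\le t\le n).
\]
\end{lemma}

\Proof By Lemma \ref{le2}, all values of $|\partial\rho/\partial z|$ occurring during training are at most $2n$. So $|\beta_k^{(t)}|\le\gamma_n+2n^2\eta\le3n^2/K$. We have $\lambda_n\le n^{12}K$ and $\sigma'(z)\le e^{-|z|}$. As long as $|\bar x^Tw_k^{(t)}|\ge L-1$ for all $x\in S$, one step therefore changes each of these values by at most $6n^{15}De^{1-L}\le1/n$. By induction the total change is at most one, and $e^{1-L}\le1/n$ gives the assertion. \hfill$\Box$

\medskip
The initial values $\omega_k=(a_k^{(0)},w_k^{(0)}/s_n)$ are independent copies of $\omega=(a,W)$, where $W$ is standard normal in $\R^D$. We call a value $\omega$ \textit{stable} if there is a function $e(\omega,\cdot):S\to\{0,1\}$ such that $\omega_k=\omega$ implies
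\[
|\sigma(\bar x^Tw_k^{(t)})-e(\omega,x)|\le1/n\qquad(x\in S,\ 1\le t\le n),
\]
whatever the initial values of the other neurons are. This function is then unique. For $u:S\to\R$ let $\|u\|_*$ be the infimum of $(\EXP\phi(\omega)^2)^{1/2}$ over all $\phi$ which vanish outside the stable values and satisfy
\begin{equation}\label{rep}
u(x)=\EXP\{\phi(\omega)e(\omega,x)\}\qquad(x\in S).
\end{equation}
Clearly $\|\cdot\|_*$ is homogeneous and satisfies the triangle inequality.

\begin{lemma}\label{le4}
For every $u:S\to\R$,
\[
\EXP F_n(f_{\hat t})\le F_n(u)+9\|u\|_*^2\,n^{-13/15}+13n^{-2/15}.
\]
\end{lemma}

\Proof We may assume $F_n(u)\le4$ and $\|u\|_*<\infty$. Let $\phi$ be as in (\ref{rep}), set $B=\EXP\phi(\omega)^2$, and apply Lemma \ref{le2} with $\beta_k=\phi(\omega_k)/K$. Then $\EXP\{K\|\beta\|^2\}=B$. For all $1\le t\le n$ and $x\in S$,
\[
|f_{t,\beta}(x)-u(x)|\le\Big|\frac1K\sum_k\phi(\omega_k)e(\omega_k,x)-u(x)\Big|+\frac1{nK}\sum_k|\phi(\omega_k)|=:\Delta(x),
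\]
and $\EXP\Delta(x)^2\le2B/K+2B/n^2\le4B/n$. Since $F_n(f_{t,\beta})^{1/2}\le F_n(u)^{1/2}+(\av_i\Delta(X_i)^2)^{1/2}$, we get
\[
\EXP\max_{1\le t\le n}F_n(f_{t,\beta})\le F_n(u)+8\sqrt{B/n}+4B/n.
\]
It remains to use $8\sqrt{B/n}\le4Bn^{-13/15}+4n^{-2/15}$. \hfill$\Box$

\medskip
The next lemma describes what guessing contributes. Let
\[
G=\{w\in\R^D:|\bar x^Tw|\ge\tau_n\text{ for all }x\in S\}.
\]
By Lemma \ref{le3}, every $\omega$ with $W\in G$ is stable with $e(\omega,x)=1_{\{\bar x^TW>0\}}$. Moreover, $\PROB\{W\notin G\}\le n\tau_n=1/L$.

\begin{lemma}\label{le5}
We have $\|1\|_*^2\le8$, and $\|v\|_*^2\le c_4D\sum_{x\in S}v(x)^2$ for every $v:S\to\R$.
\end{lemma}

\Proof Since $G=-G$, the function $\phi=2\cdot1_G(W)/\PROB\{W\in G\}$ represents the constant one, which gives the first assertion. For $b\in\R^S$ let $H_b(w)=\sum_{x\in S}b_x1_{\{\bar x^Tw>0\}}$, and define a symmetric matrix $M$ by $b^TMb=\EXP\{H_b(W)^21_G(W)\}$. It suffices to show
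\begin{equation}\label{eig}
b^TMb\ge\|b\|^2/(c_4D).
\end{equation}
Indeed, for $b=M^{-1}v$ the function $\phi=H_b(W)1_G(W)$ then represents $v$, and $\EXP\phi^2=v^TM^{-1}v$.

In the \textit{first step} we show $\EXP H_b(W)^2\ge c_5\|b\|^2/D$. We have
\[
\PROB\{\bar x^TW>0,\ \bar z^TW>0\}=\frac14+\frac1{2\pi}\arcsin\frac{\kappa(x,z)}D
=\frac14+\frac1{2\pi}\sum_{j\ge0}\frac{\binom{2j}{j}}{4^j(2j+1)}\Big(\frac{\kappa(x,z)}D\Big)^{2j+1}.
\]
Each matrix $((\kappa(x,z)/D)^{2j+1})_{x,z\in S}$ is positive semidefinite with diagonal one. For $x\ne z$ we have $|\kappa(x,z)|\le D-2$. So for $j\ge D^2$ the absolute off-diagonal row sums are at most $2^de^{-4D}\le1/2$, and the smallest eigenvalue is at least $1/2$. The coefficients are of order $j^{-3/2}$, and summation over $j\ge D^2$ gives the claim.

In the \textit{second step} we bound the size of $J=\{x\in S:|\bar x^TW|\le3/n\}$. If $\bar x_1,\dots,\bar x_j$ are linearly independent, their Gram determinant is a positive integer. The density of $(\bar x_i^TW)_{i\le j}$ is then at most $(2\pi)^{-j/2}$, so all $j$ points lie in $J$ with probability at most $(3/n)^j$. A subspace of dimension $j$ contains at most $2^j$ sign vectors. Hence at most $c_6n^j$ tuples in $S^{60}$ have rank $j$, and $\EXP|J|^{60}\le c_7$. By Markov's inequality the event
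\[
A=\{|J|\le L/4,\ |W_0|\le n\}
\]
satisfies $\PROB(A^c)\le c_8/n^2$.

In the \textit{third step} we show (\ref{eig}). Let $Z$ be an independent standard normal variable, and obtain $W'$ from $W$ by replacing $W_0$ by $\sqrt{1-n^{-2}}\,W_0+Z/n$. Then $W'$ is standard normal. Condition on $W$ and assume that $A$ holds. If $|Z|\le1$, then $|W_0'-W_0|\le2/n$, so for $x\notin J$ the number $\bar x^TW'$ has the sign of $\bar x^TW$ and absolute value at least $\tau_n$. For each $x\in J$ the conditional probability of $|\bar x^TW'|<\tau_n$ is at most $n\tau_n=1/L$. So the event $\{|Z|\le1,\ W'\in G\}$ has conditional probability at least $0.68-1/4\ge1/3$. On this event
\[
H_b(W)^2\le2H_b(W')^21_G(W')+\frac L2\sum_{x\in J}b_x^2.
\]
Taking expectations, and using $H_b^2\le n\|b\|^2$ on $A^c$, we obtain
\[
\EXP H_b(W)^2\le6\,b^TMb+\Big(\frac{9L}{2n}+\frac{c_8}n\Big)\|b\|^2.
\]
Together with the first step and (\ref{large}) this implies (\ref{eig}). \hfill$\Box$

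\medskip
We turn to the neurons which learn. The first gradient step writes prescribed combinations of three data points into their weights.

\begin{lemma}\label{le6}
Let $z_1,z_2,z_3\in S$ be in general position with $|Y(z_j)|\ge1/n$. Let $\alpha_1,\alpha_2,\alpha_3\in[1,2D^3]$ and $\varsigma\in\{-1,1\}$. There is a set $E$ with $\PROB\{\omega\in E\}\ge c_9D^{-20}s_n^{-3}$ such that
\begin{equation}\label{slab}
\{x\in S:|\bar x^TW|<\tau_n\}=\{z_1,z_2,z_3\}\qquad\text{for }\omega\in E,
\end{equation}
and such that $\omega_k\in E$ implies
\begin{equation}\label{copy}
\Big|\frac{\bar x^Tw_k^{(1)}}{n^3}-\varsigma\sum_{j=1}^3\alpha_j\,\mathrm{sign}(Y(z_j))\,\kappa(x,z_j)\Big|\le\frac1{4D^2}\qquad(x\in S).
\end{equation}
\end{lemma}

\Proof In the \textit{first step} we define $E$. Set
\[
\Lambda=\frac{2\lambda_n\gamma_n}{n}=2n^{73/15},\qquad\delta=\frac1{32D^6},\qquad v_j=\frac{n^3\alpha_j}{\Lambda|Y(z_j)|}.
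\]
From $1/n\le|Y(z_j)|\le n$ and (\ref{large}) we get $n^{-3}\le v_j\le1/8$. On $[0,\infty)$ the function $\sigma'$ decreases from $1/4$ to zero, and $|(\log\sigma')'|\le1$. Hence
\[
I_j=\{y\ge0:v_j\le\sigma'(y)\le(1+\delta)v_j\}
\]
is an interval of length at least $\delta/2$. It is contained in $[0,3\log n]\subseteq[0,L)$. Let $E$ be given by the conditions $a=\varsigma$, $s_n\bar z_j^TW\in I_j$ for $j=1,2,3$, and $\tau_n\le|\bar x^TW|\le n$ for all other $x\in S$. Then (\ref{slab}) holds.

In the \textit{second step} we bound the probability of $E$. Consider a vector $\sum_jb_j\bar z_j$. Its component $0$ is $\sum_ib_i$, and for each $j$ it has a component equal to $\pm(\sum_ib_i-2b_j)$. If the vector vanishes, then all $b_j$ vanish. If it equals some $\bar x$, then $b_j\in\{0,1\}$ and $\sum_jb_j=1$, so $x\in\{z_1,z_2,z_3\}$. Thus $\bar z_1,\bar z_2,\bar z_3,\bar x$ are linearly independent for every other $x\in S$.

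The Gram matrix $\Sigma$ of $\bar z_1,\bar z_2,\bar z_3$ has determinant in $[1,D^3]$ and eigenvalues in $[1/(9D^2),3D]$. For $y\in[0,\tau_n]^3$ we get $y^T\Sigma^{-1}y\le1$. So the density of $(\bar z_j^TW)_j$ is at least $c_{10}D^{-3/2}$ on this cube, and the three interval conditions hold with probability at least $c_{10}D^{-3/2}(\delta/(2s_n))^3$.

Given such values $y$, every other $\bar x^TW$ is normal with mean at most $\sqrt D$ in absolute value. Its variance is a quotient of Gram determinants and lies in $[D^{-3},D]$. The remaining conditions on $W$ therefore fail with conditional probability at most $n(\tau_nD^{3/2}+2D/n^2)\le1/2$. This gives the bound on $\PROB\{\omega\in E\}$.

In the \textit{third step} we show (\ref{copy}). Since $|f_0|\le n^{-6}$, both loss functions lead to
\[
w_k^{(1)}=w_k^{(0)}+a_k^{(0)}\Lambda\sum_{z\in S}\tilde Y(z)\,\sigma'(\bar z^Tw_k^{(0)})\,\bar z,\qquad|\tilde Y(z)-Y(z)|\le n^{-5}.
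\]
Multiply by $\bar x^T/n^3$ and let $\omega_k\in E$. The term $w_k^{(0)}$ contributes at most $s_n/n^2=n^{-14/15}$. The points $z\notin\{z_1,z_2,z_3\}$ contribute at most $2\Lambda De^{-L}/n^2$, and replacing $\tilde Y(z_j)$ by $Y(z_j)$ costs at most $\Lambda Dn^{-8}$. By (\ref{large}) these errors add up to at most $1/(16D^2)$. Finally, $\Lambda|Y(z_j)|\sigma'(\bar z_j^Tw_k^{(0)})/n^3\in[\alpha_j,(1+\delta)\alpha_j]$, which causes an error of at most $6\delta D^4=3/(16D^2)$. \hfill$\Box$

\begin{lemma}\label{le7}
Let $d$ be even and let $\X$ satisfy (C1) and (C2). Let $\varsigma\in\{-1,1\}$, and let $P,Q\subseteq S\cap\X$ have $p$ elements each, with $\varsigma Y(z)\ge1/n$ on $P$ and $\varsigma Y(z)\le-1/n$ on $Q$. Then there is $U:S\to[-2D^3,2D^3]$ with $\|U\|_*^2\le c_{11}D^{26}n^{4/5}$ and
\[
U(x)=\frac{p\,\chi_P(x)^2-1}{p-1}\qquad(x\in S\cap\X).
\]
\end{lemma}

\Proof In the \textit{first step} we write $\chi(x,z_1)\chi(x,z_2)$ as a linear combination of threshold functions. Let $\V$ be the set of all numbers $(k_1+D^2k_2)/k_3$ with odd $k_1,k_2,k_3\in\{1,\dots,D\}$. Then $|\V|\le D^3$ and $\V\subseteq[D,2D^3]$. If two triples give the same number, then
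\[
k_1k_3'-k_1'k_3=D^2(k_2'k_3-k_2k_3').
\]
The left side is less than $D^2$ in absolute value, so both sides vanish and $k_1k_2(k_3')^2=k_1'k_2'k_3^2$. Odd squares are congruent to one modulo $8$. Hence the number determines $k_1k_2$ modulo $8$. Define $\Gamma:\V\to\{-1,1\}$ by $\Gamma=1$ if and only if this residue is one. Taking successive differences, we can write
\[
\Gamma(y)=\sum_{v\in\V}b_v1_{\{y\ge v\}}\quad(y\in\V),\qquad|b_v|\le2.
\]
Let $\mathcal T$ be the set of the $p^2(p-1)$ triples $\bz=(z_1,z_2,z_3)$ with distinct $z_1,z_2\in P$ and $z_3\in Q$. Since $d$ is even, $\kappa$ never vanishes, and we can set
\[
R_\bz(x)=\frac{\kappa(x,z_1)+D^2\kappa(x,z_2)}{\kappa(x,z_3)},\qquad
U(x)=\av_{\bz\in\mathcal T}\sum_{v\in\V}b_v1_{\{R_\bz(x)\ge v\}}.
\]
Then $|U|\le2D^3$. For $x\in\X$ the inner sum equals $\chi(x,z_1)\chi(x,z_2)$ by (C1), which gives the stated formula.

In the \textit{second step} we bound $\|U\|_*$. For $\bz\in\mathcal T$ and $v\in\V$ let $E_{\bz,v}$ be the set from Lemma \ref{le6} for $(\alpha_1,\alpha_2,\alpha_3)=(1,D^2,v-1/(2D^2))$. The term subtracted in (\ref{copy}) equals
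\[
\kappa(x,z_3)\Big(R_\bz(x)-v+\frac1{2D^2}\Big).
\]
The difference $R_\bz(x)-v$ is zero or at least $1/D^2$ in absolute value. So this term is at least $1/(2D^2)$ in absolute value, and $\bar x^Tw_k^{(1)}$ has the same sign and absolute value at least $n^3/(4D^2)\ge L$. By Lemma \ref{le3} all $\omega\in E_{\bz,v}$ are stable, with $e(\omega,x)=1_{\{R_\bz(x)\ge v\}}$ if $\kappa(x,z_3)>0$ and $e(\omega,x)=1_{\{R_\bz(x)<v\}}$ otherwise. In the second case we use the latter indicator in the definition of $U$. This affects only points outside $\X$ and preserves $|U|\le2D^3$. Now $U$ is represented by
\[
\phi=\frac1{|\mathcal T|}\sum_{\bz\in\mathcal T}\sum_{v\in\V}\frac{b_v\,1_{E_{\bz,v}}}{\PROB\{\omega\in E_{\bz,v}\}}.
\]
By (\ref{slab}), a value $\omega\in E_{\bz,v}$ determines $\bz$ up to the order of $z_1$ and $z_2$. So at most $2D^3$ terms are nonzero at any $\omega$, and the Cauchy--Schwarz inequality yields
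\[
\EXP\phi(\omega)^2\le2D^3\cdot\frac{4D^3}{|\mathcal T|}\cdot\frac{D^{20}s_n^3}{c_9}\le c_{11}D^{26}n^{16/5-12/5}.
\]
\hfill$\Box$

\medskip
From now on expectations refer to the data as well.

\begin{lemma}\label{le8}
We have
\[
\EXP\int|m_n-m|^2d\PROB_X\le\EXP F_n(f_{\hat t})-\EXP|m(X)-Y|^2+32Dn^{-1/15}.
\]
\end{lemma}

\Proof By Lemma \ref{le2}, $f_{\hat t}$ is a linear combination of neurons whose coefficients have absolute sum at most $2n^{13/30}$. Because of $\sigma(z)=\int1_{\{z>y\}}\sigma'(y)\,dy$, each neuron is a mixture of indicator functions of half-spaces, whatever its weights are. By Sauer's lemma half-spaces induce at most $(2^d+1)^D\le2^{D^2}$ subsets of the cube. By Massart's lemma these indicator functions and their negatives have Rademacher complexity at most $2D/\sqrt n$. The map $z\mapsto(T_1z-y)^2$ is $4$-Lipschitz. Symmetrization and contraction (cf.\ Chapter 26 in Shalev-Shwartz and Ben-David (2014)) therefore give
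\[
\EXP|m_n(X)-Y|^2-\EXP\Big\{\frac1n\sum_{i=1}^n|m_n(X_i)-Y_i|^2\Big\}\le2\cdot4\cdot2n^{13/30}\cdot\frac{2D}{\sqrt n}.
\]
The assertion follows from $(T_1z-y)^2\le\rho(y,z)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{th1}}

Fix $\ell\in\Li$ and $\theta\in[0,1]$. In the \textit{first step of the proof} we show that for every data set there is $u:S\to\R$ with
\begin{equation}\label{comp}
F_n(u)\le F_n(\theta h_\ell)+4/n\quad\text{and}\quad\|u\|_*^2\le c_{12}D^{26}n^{4/5}.
\end{equation}
For $\varsigma\in\{-1,1\}$ let $S_\varsigma=\{x\in S:\varsigma Y(x)\ge1/n\}$. If $u$ takes only the values $\pm\theta$, then
\[
F_n(u)-F_n(\theta h_\ell)=\frac2n\sum_{x\in S}Y(x)(\theta h_\ell(x)-u(x)),
\]
and the points outside $S_1\cup S_{-1}$ contribute at most $4/n$. We distinguish three cases.

If $|S_\varsigma|<p$ for some $\varsigma$, take $u=\varsigma\theta(2\cdot1_{S_\varsigma}-1)$. On $S_1\cup S_{-1}$ it equals $\theta\,\mathrm{sign}(Y(x))$, so (\ref{comp}) follows from Lemma \ref{le5}.

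If $|S_\varsigma\cap\ell|<p$ for both $\varsigma$, take $u=\theta(2\cdot1_{(S_1\cup S_{-1})\cap\ell}-1)$. On $S_1\cup S_{-1}$ it equals $\theta h_\ell$, and Lemma \ref{le5} again gives (\ref{comp}).

Otherwise there are $\varsigma$ and sets $P\subseteq S_\varsigma\cap\ell$ and $Q\subseteq S_{-\varsigma}$ with $p$ elements each. Take $u=\theta h_\ell$, let $U$ be the function from Lemma \ref{le7}, and write $h_\ell=2U-1+v$ on $S$. On $\ell$ we have $U=1$ by (C1), so $v=0$. Outside $\ell$ we have $v=-2U$ and $|U|\le\max\{\chi_P^2,1/(p-1)\}\le1$. By (\ref{large}) we have $p\ge d^3$. So (C3) shows that $U^2\le p^{-1/4}$ at all but $p$ of these points. Hence
\[
\sum_{x\in S}v(x)^2\le4(p+np^{-1/4})\le8p,
\]
and (\ref{comp}) follows from Lemmas \ref{le5} and \ref{le7}.

In the \textit{second step of the proof} we conclude. Lemma \ref{le4} and (\ref{comp}) give
\[
\EXP F_n(f_{\hat t})\le\EXP|\theta h_\ell(X)-Y|^2+c_{13}D^{26}n^{-1/15}.
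\]
The assertion follows from Lemma \ref{le8} and
\[
\EXP|\theta h_\ell(X)-Y|^2-\EXP|m(X)-Y|^2=\int|\theta h_\ell-m|^2d\PROB_X.
\]
\hfill$\Box$

\subsection{Proof of Theorem \ref{th2}}

For $f:\X\to\R$ set $\|f\|_\X^2=\av_\X f^2$ and $\delta_\ell(f)=\av_\ell f-\av_\X f$.

In the \textit{first step of the proof} we compute a spectral bound. Let $I$ be the incidence matrix of lines and points, $O$ the $0$-$1$ matrix of orthogonality between points, and $J$ the all-one matrix. Two distinct points lie on one common line if they are orthogonal, and on none otherwise. So $I^TI=q\,\mathrm{Id}+O$. A point is orthogonal to $q^2+q+1$ points, and two distinct points are both orthogonal to $q+1$ points. So $O^2=q^2\,\mathrm{Id}+(q+1)J$. Hence $I$ has norm at most $\sqrt{2q}$ on functions with mean zero, and
\begin{equation}\label{spec}
\av_{\ell\in\Li}\delta_\ell(f)^2\le\frac{2q}{(q+1)^2}\|f\|_\X^2\le\frac2q\|f\|_\X^2.
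\end{equation}
Alon, Moran and Yehudayoff (2016) proved the following: if an $N\times N$ matrix with entries $0$ and $1$ has $\Delta\le N/2$ ones in each row and column and second singular value $\sigma_2$, then its signed version has sign rank at least $\Delta/\sigma_2$. The sign rank is the dimension complexity, so $\Delta=q+1$ gives a).

In the \textit{second step of the proof} we show b) and c). It suffices to bound the mean error over $\ell$ for a fixed space. We have
\[
\Phi_\ell(f):=\int fh_\ell\,d\mu_\ell=\frac12\delta_\ell(f)+\av_\X(f1_\ell),
\]
and the last term is at most $\|f\|_\X/q$ in absolute value. So (\ref{spec}) implies
\begin{equation}\label{corr}
\av_{\ell\in\Li}\Phi_\ell(f)^2\le2\|f\|_\X^2/q.
\end{equation}
Moreover,
\begin{equation}\label{low}
\int|f-h_\ell|^2d\mu_\ell\ge1-2\Phi_\ell(f)+\frac12\|f\|_\X^2.
\end{equation}
Let $g_1,\dots,g_M$ be an orthonormal basis of the linear space with respect to $\|\cdot\|_\X$. The minimum of the right side of (\ref{low}) over the space is $1-2\sum_j\Phi_\ell(g_j)^2$, and (\ref{corr}) gives b).

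In c) we can write $f=\sum_jb_jg_j$ on $\X$ with $\|b\|\le M$, where the $g_j$ are fixed functions with $\sum_jg_j(x)^2\le1$. Then $\Phi_\ell(f)\le M(\sum_j\Phi_\ell(g_j)^2)^{1/2}$. By (\ref{corr}) the mean of this bound is at most $M\sqrt{2/q}$, and (\ref{low}) gives c).

In the \textit{third step of the proof} we show d). Let $\EXP_\ell$ refer to $X\sim\mu_\ell$ and $Y=h_\ell(X)$, and let $\EXP_0$ refer to the uniform distribution on $\X\times\{-1,1\}$. For a query $\varphi$,
\[
\EXP_\ell\varphi-\EXP_0\varphi=\frac12\delta_\ell(\varphi(\cdot,1))+\frac12\av_\X\big((\varphi(\cdot,1)-\varphi(\cdot,-1))1_\ell\big).
\]
The last term is at most $q^{-2}$ in absolute value. By (\ref{spec}) the mean square of the difference is at most $2/q$. So it exceeds $\tau$ in absolute value for at most a fraction $2/(q\tau^2)$ of the lines.

Answer each query by $\EXP_0\varphi$ whenever this is permitted, and fix the randomness of the algorithm. For all but a fraction $2M/(q\tau^2)$ of the lines, the algorithm returns the function $f$ which it returns when all answers are $\EXP_0\varphi$. By the second step, applied to the span of $f$, the error of $f$ is at least $1-y_\ell$ for numbers $y_\ell\ge0$ with mean at most $4/q$. This gives d). \hfill$\Box$

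\subsection{Proof of Theorem \ref{th3}}

In the \textit{first step of the proof} we define the encoding. Let $d_0=512r$ and $p_0=d_0^3$. By Lemma \ref{le1} there is a circuit with fan-in two and size polynomial in $r$ which takes the bits of $\xi\in\Fq^4$, checks that $\xi$ represents a point, and computes its code word in $\{-1,1\}^{d_0}$. For each input and each gate append the block $(y,y,y,y,1,1,1,1)$ to the code word, where $y\in\{-1,1\}$ is its value. Let $\X\subseteq\{-1,1\}^d$ be the set of the extended words.

Each block adds $0$ or $8$ to $\kappa$. So (C1), (C2), and (C3) for sets of size $p_0$, remain valid. The proof of Theorem \ref{th2} uses only values on $\X$ and applies without change.

Membership in $\X$ is equivalent to at most $D$ conditions on at most three components each. They prescribe the form of the blocks, the values of the gates, the result of the check and the first $d_0$ components. Let $\nu(x)$ be the number of conditions violated by $x$. Then $\nu=0$ on $\X$ and $\nu\ge1$ elsewhere. Furthermore, $\nu$ is a multilinear polynomial of degree at most three whose coefficients have absolute sum at most $8D$.

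In the \textit{second step of the proof} we approximate $\nu$. Since $\bar x_0=1$, each monomial of $\nu$ is a product of one or three distinct components of $\bar x$. Conditioning on $\bar x^TW$ shows for distinct $i,j,k$ that
\[
\EXP\{W_i1_{\{\bar x^TW>0\}}\}=\frac{\bar x_i}{\sqrt{2\pi D}},\qquad
\EXP\{W_iW_jW_k1_{\{\bar x^TW>0\}}\}=-\frac{\bar x_i\bar x_j\bar x_k}{\sqrt{2\pi D^3}}.
\]
Hence $\nu(x)=\EXP\{\phi(W)1_{\{\bar x^TW>0\}}\}$ for some $\phi$ with $(\EXP\phi(W)^2)^{1/2}\le21D^{5/2}$. For fixed data let $\tilde\nu$ be the function on $S$ represented by $\phi1_G$. Since $\PROB\{W\notin G\}\le1/L$,
\begin{equation}\label{nu}
\|\tilde\nu\|_*\le21D^{5/2}\quad\text{and}\quad|\tilde\nu-\nu|\le21D^{5/2}n^{-1/60}.
\end{equation}

In the \textit{third step of the proof} we construct $u:S\to\R$ with $uh_\ell\ge1$. Let $S_1=S\cap\ell$ and $S_{-1}=(S\cap\X)\setminus\ell$. If $|S_1|<p$, take $u=2\cdot1_{S_1}-1$. If $|S_{-1}|<p$, take $u=1-2\cdot1_{S_{-1}}-2\nu$.

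Otherwise choose $P\subseteq S_1$ and $Q\subseteq S_{-1}$ with $p$ elements each, let $U$ be the function from Lemma \ref{le7}, and set $C=\{x\in S_{-1}:|\chi_P(x)|>1/2\}$. We have $p\ge p_0$, and $\chi_P$ is the mean of $\chi_{P'}$ over all $P'\subseteq P$ with $p_0$ elements. So each $x\in C$ satisfies $|\chi_{P'}(x)|>1/4\ge p_0^{-1/16}$ for at least a quarter of these subsets, and (C3) implies $|C|\le4p_0\le4p$. Take
\[
u=4U-2-3\cdot1_C-10D^3\nu.
\]
On $S_1$ we have $u=2$. On $S_{-1}$ we have $U\le\chi_P^2$ and hence $u\le-1$. Outside $\X$ we have $u\le8D^3-2-10D^3\le-1$.

In the \textit{fourth step of the proof} we conclude. Obtain $\tilde u$ from $u$ by replacing $\nu$ by $\tilde\nu$. Since $F_n(u)=0$ for the squared hinge loss, (\ref{nu}) gives $F_n(\tilde u)\le c_{14}D^{11}n^{-1/30}$. By (\ref{nu}) and Lemmas \ref{le5} and \ref{le7} we have $\|\tilde u\|_*^2\le c_{15}D^{26}n^{4/5}$. Lemmas \ref{le4} and \ref{le8} now yield the assertion. \hfill$\Box$

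\begin{thebibliography}{99}
\bibitem{} Abbe, E., Kamath, P., Malach, E., Sandon, C., and Srebro, N. (2021). On the power of differentiable learning versus PAC and SQ learning. \textit{NeurIPS}.
\bibitem{} Abbe, E., and Sandon, C. (2020). On the universality of deep learning. \textit{NeurIPS}.
\bibitem{} Allen-Zhu, Z., and Li, Y. (2019). What can ResNet learn efficiently, going beyond kernels? arXiv:1905.10337.
\bibitem{} Alon, N., Moran, S., and Yehudayoff, A. (2016). Sign rank versus VC dimension. \textit{COLT}; arXiv:1503.07648.
\bibitem{} Balcan, M.-F., and Blum, A. (2006). On a theory of learning with similarity functions. \textit{ICML}.
\bibitem{} Barzilai, D. (2026). A distribution-free separation between learned and fixed features. arXiv:2610.25335.
\bibitem{} Boenisch, F., Dziedzic, A., Schuster, R., Shamsabadi, A. S., Shumailov, I., and Papernot, N. (2023). When the curious abandon honesty: Federated learning is not private. \textit{IEEE EuroS\&P}.
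\bibitem{} Chen, Z., Liang, Y., and Wang, X. (2026). Distribution-free learning by ordinary SGD can require superpolynomial dimension in fixed features. arXiv:2612.26136.
\bibitem{} Chor, B., and Goldreich, O. (1988). Unbiased bits from sources of weak randomness and probabilistic communication complexity. \textit{SIAM J. Comput.} \textbf{17}.
\bibitem{} Damian, A., Lee, J. D., and Soltanolkotabi, M. (2022). Neural networks can learn representations with gradient descent. arXiv:2206.15144.
\bibitem{} Daniely, A., and Malach, E. (2020). Learning parities with neural networks. arXiv:2002.07400.
\bibitem{} Drews, S., and Kohler, M. (2022). On the universal consistency of an over-parametrized deep neural network estimate learned by gradient descent. arXiv preprint.
\bibitem{} Feldman, V. (2017). A general characterization of the statistical query complexity. \textit{COLT}.
\bibitem{} Feldman, V., Kamath, P., and Srebro, N. (2026). Invited open problem: Is the power of deep learning over linear models inherently distribution dependent? \textit{COLT}, PMLR \textbf{336}, 7117--7122.
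\bibitem{} Forster, J. (2002). A linear lower bound on the unbounded error probabilistic communication complexity. \textit{J. Comput. System Sci.} \textbf{65}.
\bibitem{} Kamath, P., Montasser, O., and Srebro, N. (2020). Approximate is good enough: Probabilistic variants of dimensional and margin complexity. \textit{COLT}; arXiv:2003.04180.
\bibitem{} Karchmer, A., and Malach, E. (2025). The power of random features and the limits of distribution-free gradient descent. \textit{ICML}, PMLR \textbf{267}, 29078--29097.
\bibitem{} Kearns, M. (1998). Efficient noise-tolerant learning from statistical queries. \textit{J. ACM} \textbf{45}.
\bibitem{} Kohler, M. (2025). On the rate of convergence of an over-parametrized deep neural network regression estimate learned by gradient descent. arXiv:2504.03405.
\bibitem{} Kohler, M., and Krzy\.zak, A. (2022). Analysis of the rate of convergence of an over-parametrized deep neural network estimate learned by gradient descent. arXiv:2210.01443.
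\bibitem{} Patel, S. (2026). A separation between distribution-free SQ learning and dimension complexity. arXiv:2609.19780.
\bibitem{} Shalev-Shwartz, S., and Ben-David, S. (2014). \textit{Understanding Machine Learning}. Cambridge University Press.
\end{thebibliography}

\end{document}
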